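\documentclass{amsart}
\usepackage{amssymb, enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\oo}{\check{o}}
\DeclareMathOperator{\cdim}{conf.dim_{AR}}
\DeclareMathOperator{\Hdim}{Hdim}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}

\begin{document}

\title[Rigidity for Anosov representations]{Rigidity for Anosov representations of minimal critical exponent}
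\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Anosov representation, conformal dimension, critical exponent}

\begin{abstract}
Let $\rho$ be a representation of a hyperbolic group $\Gamma$ into a simple Lie group $G$ that is Anosov with respect to a simple root $\alpha$. We prove that the critical exponent of $\rho$ associated to $\alpha$ is at least the Ahlfors regular conformal dimension $Q$ of $\partial\Gamma$. If $Q>1$ and $\rho$ is Zariski dense, then equality holds only for uniform lattices in groups of real rank one. For three explicit families of pairs $(G,\alpha)$ we need a further hypothesis, which holds, for example, if $\rho$ is Borel Anosov or $\Gamma$ is itself a rank-one lattice. This carries the rigidity theorems of Bonk--Kleiner and David--Kinneberg to higher rank.

The proof constructs $Q$-harmonic functions on the limit set and moves their poles by analytic continuation. It rests on a structure theorem for the limit set in the full flag manifold.
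\end{abstract}

\maketitle

\section{Introduction}

Bowen \cite{Bo} discovered that a quasi-Fuchsian deformation of a closed surface group strictly increases the Hausdorff dimension of its limit set, unless the group stays Fuchsian. Bourdon \cite{Bou} proved the corresponding statement for uniform lattices in the other rank-one Lie groups. For a general hyperbolic group $\Gamma$, the candidate for the minimal dimension is $\cdim(\partial\Gamma)$, the infimum of the dimensions of Ahlfors regular metrics on $\partial\Gamma$ that are quasisymmetric to a visual metric. The next theorem is due to Bonk and Kleiner for real hyperbolic spaces, and to David and Kinneberg in general.

\begin{theorem}[\cite{BK}, \cite{DK}]\label{DKthm}
Suppose that a non-elementary group $\Gamma$ acts convex-cocompactly on a rank-one symmetric space $X$ of maximal curvature $-1$. Then its limit set has Hausdorff dimension at least $\cdim(\partial\Gamma)$. In the case of equality, $\Gamma$ acts cocompactly on a totally geodesic subspace of $X$.
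\end{theorem}

In higher rank, convex-cocompact actions are replaced by Anosov representations \cite{La,GW}. Throughout, $G$ is a connected non-compact simple Lie group with trivial center, $\kappa$ is its Cartan projection, and $\alpha$ is a simple restricted root. A representation $\rho\colon\Gamma\to G$ is \emph{$\alpha$-Anosov} if $\alpha(\kappa(\rho(\gamma)))$ grows at least linearly in the word length $|\gamma|$ \cite{KLP,BPS}. Its \emph{simple root critical exponent} is
$$h_\alpha(\rho)=\inf\Big\{s>0:\sum_{\gamma\in\Gamma}e^{-s\alpha(\kappa(\rho(\gamma)))}<\infty\Big\}.$$
In rank one, this is the Hausdorff dimension in Theorem \ref{DKthm}.

Glorieux--Monclair--Tholozan \cite{GMT} and Pozzetti--Sambarino--Wienhard \cite{PSW} showed that $h_\alpha(\rho)$ bounds the Hausdorff dimension of the limit set, measured in a Riemannian metric on the flag manifold. That dimension can be smaller than $\cdim(\partial\Gamma)$, as it is for complex hyperbolic lattices. Rigidity theorems are known for upper bounds on various entropies \cite{PS,Sa,Zi}, and for hyperconvex subgroups of $\PSL_d(\mathbb C)$ \cite{FPV,CZZ}. Our aim is to prove the analog of Theorem \ref{DKthm}, with no hypothesis on the topology or regularity of the limit set.

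Call the pair $(G,\alpha)$ \emph{exceptional} if the opposition involution $\iota$ of $G$ is non-trivial but fixes $\alpha$. This happens only for the middle node of a restricted root system $A_{2n+1}$ with $n\geq1$, for the non-spin nodes of $D_{2n+1}$, and for two nodes of $E_6$.

\begin{theorem}\label{mainthm}
Let $\rho\colon\Gamma\to G$ be an $\alpha$-Anosov representation of a non-elementary hyperbolic group, and put $Q=\cdim(\partial\Gamma)$. Then
$$h_\alpha(\rho)\geq Q.$$
Suppose, moreover, that $Q>1$, that $\rho(\Gamma)$ is Zariski dense, and that at least one of the following holds:
\begin{enumerate}[(a)]
\item $(G,\alpha)$ is not exceptional;
\item $\rho$ is $\beta$-Anosov for each simple root $\beta$ adjacent to $\alpha$;
\item $Q$ is an even integer, or is the topological dimension of $\partial\Gamma$.
\end{enumerate}
Then $h_\alpha(\rho)=Q$ if and only if $G$ has real rank one and $\rho(\Gamma)$ is a uniform lattice in $G$.
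\end{theorem}

The assumption $Q>1$ is necessary: all Hitchin representations have $h_\alpha=1$, by a theorem of Potrie and Sambarino \cite{PS}. Condition (a) covers every root of every group whose Weyl group contains $-1$, including all groups of rank one or of Hermitian type. It also covers projective Anosov representations into $\PSL_d(\R)$. Passing to the Zariski closure, one recovers Theorem \ref{DKthm} for $Q>1$.

\begin{remark}
We expect that none of (a), (b), (c) is needed. We have not been able to prove this, and the case of equality remains open when all three fail.
\end{remark}

Zariski density can be traded for irreducibility. Recall that $\rho\colon\Gamma\to\SL_d(\R)$ is \emph{projective Anosov} if it is Anosov for the root $\alpha_1=\log(s_1/s_2)$, where $s_1\geq s_2$ are the two largest singular values.

\begin{corollary}\label{maincor}
Let $\rho\colon\Gamma\to\SL_d(\R)$ be irreducible and projective Anosov, with Zariski closure $H$, and let $Q=\cdim(\partial\Gamma)>1$. Assume that \textup{(c)} holds, or that no simple factor of $H$ belongs to an exceptional pair. Then $h_{\alpha_1}(\rho)=Q$ if and only if $H^\circ$ is simple of real rank one and $\rho(\Gamma)$ is a uniform lattice in $H$.
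\end{corollary}

Condition (c) holds whenever $\Gamma$ is a uniform lattice in the isometry group of a rank-one symmetric space $S\neq\mathbb H^2_\R$. So \emph{every} irreducible projective Anosov representation of such a lattice satisfies $h_{\alpha_1}\geq\Hdim(\partial S)$. By Mostow rigidity, equality holds exactly when it agrees projectively, on a subgroup of finite index, with a representation of $\operatorname{Isom}(S)^\circ$.

The proofs of Theorem \ref{DKthm} begin from the fact that the limit set realizes the conformal dimension, and hence supports a Poincar\'e inequality. In higher rank, the action on the limit set is not conformal, and we have no such metric to begin from. We use instead a subbundle of the tangent bundle of the full flag manifold on which $G$ does act conformally. If $h_\alpha(\rho)=Q$, then this bundle and a Patterson--Sullivan measure define a $\Gamma$-invariant $Q$-energy with a condenser of positive capacity. We blow up its minimizer, in the spirit of Cheeger's generalized linear functions \cite{Ch}, and find that certain rational functions with poles on the limit set are $Q$-harmonic.

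The main step is to move the poles off the limit set. The $Q$-Laplace equation is not analytic where the gradient vanishes, and such points may lie over all of $\partial\Gamma$. Theorem \ref{fibers} shows that the limit set then contains entire fibers of a map between flag manifolds, and averaging over these fibers restores analyticity. Once the poles move freely, $Q$ is determined by the root multiplicities. In higher rank, an open piece of the limit set is then forced into a smooth hypersurface, which Zariski density forbids.

Section \ref{prelims} fixes the Lie-theoretic notation. In Section \ref{anosov} we prove the inequality and construct the measure, and in Section \ref{harmsec} we construct the harmonic functions. Section \ref{fibersec} treats the fibers of the limit set and the analytic continuation. The proofs of Theorem \ref{mainthm} and Corollary \ref{maincor} are completed in Section \ref{mainproof}.

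\section{Preliminaries}\label{prelims}

We write $\lesssim$ and $\asymp$ for inequalities and equalities up to multiplicative constants.

\subsection{Flag manifolds}
Fix an Iwasawa decomposition $G=KAN$. Let $M$ be the centralizer of $A$ in $K$, let $P=MAN$, and let $N^-$ be opposite to $N$. Denote by $\Delta$ the set of simple roots, by $W$ the Weyl group, and by $w_0$ its longest element, so that $\iota=-w_0$. We represent elements of $W$ in $K$. The full flag manifold $F=G/P$ has base points $o=P$ and $\oo=w_0o$, and the pairs $(go,g\oo)$ are called \emph{transverse}.

For $g\in G$, fix a Cartan decomposition $g=kal$ with $a=e^{\kappa(g)}$, and put
$$g^+=ko,\qquad g^-=l^{-1}\oo,\qquad \beta(g)=\beta(\kappa(g))\quad\text{for }\beta\in\Delta.$$
Then $\iota\beta(g)=\beta(g^{-1})$. A sequence $g_n$ is \emph{regular} if $\beta(g_n)\to\infty$ for all $\beta\in\Delta$.

For $I\subset\Delta$, let $P_I=L_IU_I$ be the standard parabolic subgroup whose Levi factor $L_I$ has simple roots $I$. Let $U_I^-$ be opposite to $U_I$, and let $w_I$ be the longest element of the Weyl group $W_I$ of $L_I$. Set $F_\alpha=G/P_{\Delta\setminus\{\alpha\}}$. We regard functions on $F_\alpha$ as functions on $F$.

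For each $\beta\in\Delta$, there is an irreducible representation of $G$ whose highest weight $\chi_\beta$ has multiplicity one and is a positive multiple of the fundamental weight of $\beta$ (see \cite{Be}). Give it a $K$-invariant inner product for which $A$ is symmetric, and let $e_\beta$ be a unit highest weight vector. Define
$$\Phi_\beta(ko,k'\oo)=|\langle ke_\beta,k'e_\beta\rangle|\qquad\text{for }k,k'\in K.$$
This function factors through $F_\beta\times F_{\iota\beta}$, and its zero set is $G$-invariant. For $n\in N^-$ and $w\in W$,
\begin{equation}\label{bruhat}
\Phi_\beta(nwo,\oo)\neq0\iff w\in W_{\Delta\setminus\{\beta\}}.
\end{equation}
In particular, a pair is transverse exactly when no $\Phi_\beta$ vanishes on it. Write $\alpha=\sum c_\beta\chi_\beta$. Then $c_\alpha>0$, while $c_\beta<0$ for the neighbors $\beta$ of $\alpha$, and the other coefficients are zero. Let $\Phi^*$ be the product of the $\Phi_\beta^{-c_\beta}$ over the neighbors of $\alpha$.

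The subspace $\g_{-\alpha}$ of $T_oF$ is $P$-invariant: $N$ acts on it trivially, $M$ isometrically, and $a\in A$ by the scalar $e^{-\alpha(\log a)}$. It therefore defines a $G$-invariant subbundle $E\subset TF$, which we give a $K$-invariant metric. Each map $g\colon E_x\to E_{gx}$ is a similarity, whose ratio at $x=ko$ is $|g'(x)|=\prod_\beta\|gke_\beta\|^{-c_\beta}$. Since $\Phi_\beta(x,g^-)\leq e^{-\chi_\beta(\kappa(g))}\|gke_\beta\|\leq1$, we have
\begin{equation}\label{deriv}
\Phi^*(x,g^-)\leq e^{\alpha(g)}|g'(x)|\leq\Phi_\alpha(x,g^-)^{-c_\alpha}.
\end{equation}
For a smooth function $f$, we write $Df$ for the restriction of $df$ to $E$.

\subsection{Carnot coordinates}\label{carnot}
Let $\uu_\alpha$ be the sum of the spaces $\g_{-\lambda}$ over the positive roots $\lambda$ in which $\alpha$ occurs. The map $X\mapsto\exp(X)o$ identifies $\uu_\alpha$ with the open cell
$$\cC=\{x\in F_\alpha:\Phi_\alpha(x,\oo)\neq0\}.$$
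If $a=e^{\kappa(g)}$, then $a$ acts linearly in these coordinates, with norm $e^{-\alpha(g)}$.

The group $\G=\exp(\g_{-\alpha}\oplus\g_{-2\alpha})$ is a Carnot group with horizontal layer $\g_{-\alpha}$. Writing $m_\lambda=\dim\g_\lambda$, its homogeneous dimension is $Q_0=m_\alpha+2m_{2\alpha}$. Deleting all other root spaces defines a homomorphism $q\colon N^-\to\G$, which descends to a map
$$q\colon\cC\to\G,\qquad q(\exp(X)o)=\exp(X_{-\alpha}+X_{-2\alpha}).$$
Under $q$, the groups $N^-$ and $A$ act by left translations and dilations. For $v\in\g_{-\alpha}$, let
$$\pi_v(\exp(X)o)=\langle v,X_{-\alpha}\rangle.$$
If $x\in F$ lies over $\cC$, then $dq$ maps $E_x$ to the horizontal space of $\G$ and multiplies lengths by
\begin{equation}\label{tau}
\tau(x)=\Phi^*(x,\oo)\,\Phi_\alpha(x,\oo)^{-c_\alpha}.
\end{equation}
Indeed, at $x=no$ with $n\in N^-$ the ratio is $|n'(o)|^{-1}$, and $\Phi_\beta(no,\oo)=\|ne_\beta\|^{-1}$. The general case follows by continuity. Thus $\langle D\pi_v,D\pi_{v'}\rangle=\tau^2\langle v,v'\rangle$. In higher rank, $\tau$ has zeros.

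\subsection{Limit sets}
An element of $G$ is \emph{loxodromic} if it has the form $gmag^{-1}$, with $m\in M$ and $\log a$ in the open Weyl chamber. Its attracting and repelling flags are $go$ and $g\oo$. We use the following results of Benoist \cite{Be} on a Zariski dense subgroup of $G$. It has a unique minimal closed invariant set $\Lambda\subset F$, which is Zariski dense. The pairs of attracting and repelling flags of its loxodromic elements are dense in $\Lambda\times\Lambda$. Finally, no non-zero linear form is bounded on its Cartan projections.

If $\gamma_n$ is a regular sequence in the subgroup, then all limits of $\gamma_n^\pm$ lie in $\Lambda$, as one sees by applying $\gamma_n^{\pm1}$ to a generic point of $\Lambda$. The next lemma is a variant of an observation of Edwards, Lee, and Oh \cite{ELO}.

\begin{lemma}\label{thick}
If a smooth function $f$ on an open set $O\subset F$ vanishes on $\Lambda\cap O$, then it vanishes there to infinite order. In particular, $f=0$ if $f$ is real-analytic and $O$ is connected and meets $\Lambda$.
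\end{lemma}

\begin{proof}
It is enough to consider the attracting flag of a loxodromic element $gmag^{-1}$ of the subgroup. In exponential coordinates on $gN^-o$, this element acts by $\Ad(ma)$, and $\Ad(a)$ is diagonal with entries in $(0,1)$. Suppose that the Taylor series of $f$ is non-zero, and let $t$ be the largest factor by which $\Ad(a)$ multiplies one of its monomials. Then $t^{-n}f\circ\Ad(a)^n$ converges locally uniformly to a non-zero polynomial. Taking a subsequence with $m^n\to1$, we see that this polynomial vanishes on $\Lambda\cap gN^-o$. This contradicts Zariski density.
\end{proof}

In particular, the flags transverse to a given flag are dense in $\Lambda$. It follows that the action on $\Lambda\times\Lambda$ is topologically transitive. Indeed, given non-empty open sets $O_1\times O_2$ and $O_1'\times O_2'$, take a loxodromic $\gamma$ with attracting flag in $O_1'$ and repelling flag in $O_2$. For generic $x\in O_1$ and $y\in O_2'$ and large $n$, the pair $(x,\gamma^{-n}y)$ lies in the first set and its image under $\gamma^n$ lies in the second.

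\section{Anosov representations and conformal dimension}\label{anosov}

\subsection{Boundaries of hyperbolic groups}
Let $Z=\partial\Gamma$, with a visual metric of parameter $\epsilon$. For $\gamma\in\Gamma$, let $z_\gamma$ be the endpoint of a ray from the identity that passes uniformly close to $\gamma$. The \emph{cell} $S_\gamma$, of \emph{level} $|\gamma|$, is the closed ball of radius $re^{-\epsilon|\gamma|}$ about $z_\gamma$. We write $tS_\gamma$ for the concentric ball with $t$ times the radius, and we fix $r$ so that the balls $\frac12S_\gamma$ of each level cover $Z$. The following standard facts hold for each $t\geq1$ and all large $|\gamma|$, with constants depending on $t$ (see \cite{Co}).
\begin{enumerate}
\item[(S1)] The balls $tS_\gamma$ of a given level have bounded overlap.
\item[(S2)] On $tS_\gamma$, the map $\gamma^{-1}$ multiplies distances by $\asymp e^{\epsilon|\gamma|}$. The image contains a ball of definite radius, and it lies at a definite distance from $\gamma^{-1}(Z\setminus2tS_\gamma)$ and from $z_{\gamma^{-1}}$.
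\item[(S3)] For each $c>0$ there is $t$ such that $\gamma(Z\setminus B(z_{\gamma^{-1}},c))\subset tS_\gamma$.
\end{enumerate}
The conformal dimension enters our argument only through the next statement.

\begin{prop}\label{modulus}
If $Q=\cdim(Z)>0$, then there are disjoint compact sets $Z_0,Z_1\subset Z$ and $c>0$ such that
$$\limsup_{n\to\infty}\sum_{|\gamma|=n}(\osc_{S_\gamma}u)^Q\geq c$$
for every function $u\colon Z\to\R$ equal to $0$ on $Z_0$ and to $1$ on $Z_1$.
\end{prop}

\begin{proof}
Consider weights $w\geq0$ on the cells of level $|\gamma|+j$ that give total weight at least $1$ to each chain of such cells from $S_\gamma$ to $Z\setminus2S_\gamma$. Let $M_{s,j}$ be the supremum over $\gamma$ of the least value of $\sum w^s$. By the theorem of Keith--Kleiner and Carrasco Piaggio \cite{Ca}, $Q$ is the infimum of those $s$ for which $M_{s,j}\to0$. Moreover, submultiplicativity of these moduli implies that $M_{Q,j}\not\to0$; see \cite[Section 3]{Ca} and \cite[Section 3]{BouK}.

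Suppose that the proposition fails. Then every pair $Z_0,Z_1$ admits functions $u_n$, equal to $0$ on $Z_0$ and $1$ on $Z_1$, whose sums at level $n$ tend to $0$. By (S2), there is a finite list of pairs such that, for each $\gamma$, one of them has $\gamma^{-1}S_\gamma\subset Z_0$ and $\gamma^{-1}(Z\setminus2S_\gamma)\subset Z_1$. There is also $j_0$ such that $\gamma^{-1}$ maps each cell $S$ of level $|\gamma|+j$ that meets $2S_\gamma$ into a cell of level $j-j_0$, with boundedly many going into each. The weights $w(S)=\osc_S(u_{j-j_0}\circ\gamma^{-1})$ on these cells then show that $M_{Q,j}\to0$, a contradiction.
\end{proof}

\subsection{The lower bound}
Let $\rho$ be $\alpha$-Anosov, and hence also $\iota\alpha$-Anosov. We write $\gamma$ for $\rho(\gamma)$. There are equivariant embeddings $\xi\colon Z\to F_\alpha$ and $\xi^*\colon Z\to F_{\iota\alpha}$ with the following properties \cite{GW,KLP,BPS}. If $\gamma_n\to z$ and $\gamma_n^{-1}\to\omega$, then $\gamma_n^+\to\xi(z)$ in $F_\alpha$ and $\gamma_n^-\to\xi^*(\omega)$ in $F_{\iota\alpha}$. Also, $\Phi_\alpha(\xi(z),\xi^*(\omega))=0$ if and only if $z=\omega$.

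By (S2), it follows that $\Phi_\alpha(\xi(\cdot),\gamma^-)\gtrsim1$ on $\gamma^{-1}(tS_\gamma)$ when $|\gamma|$ is large. In other words, if $\gamma=kal$, then
\begin{equation}\label{compact}
l\,\xi(\gamma^{-1}(tS_\gamma))\text{ lies in a compact subset of $\cC$ that depends only on $t$.}
\end{equation}
Applying $ka$, we obtain
\begin{equation}\label{diam}
\diam\xi(tS_\gamma)\lesssim e^{-\alpha(\gamma)}.
\end{equation}

Suppose that $Q>0$, and put $\Sigma_n(s)=\sum_{|\gamma|=n}e^{-s\alpha(\gamma)}$. Call $f\in C^\infty(F_\alpha)$ \emph{admissible} if $f\circ\xi$ equals $0$ on $Z_0$ and $1$ on $Z_1$. Applying Proposition \ref{modulus} and \eqref{diam} to such a function gives
\begin{equation}\label{diverge}
\limsup_{n\to\infty}\Sigma_n(Q)>0.
\end{equation}
This proves the inequality $h_\alpha(\rho)\geq Q$ in Theorem \ref{mainthm}.

\subsection{A conformal measure}
\emph{From here until the end of the proof of Theorem \ref{mainthm}, we assume that $\rho(\Gamma)$ is Zariski dense and that $h_\alpha(\rho)=Q>1$.} The limit set $\Lambda\subset F$ projects onto $\xi(Z)$, which defines an equivariant continuous map $p\colon\Lambda\to Z$. Any other root for which $\rho$ is Anosov defines the same map, since they agree on attracting flags. For $Y\subset Z$, an integral over $Y$ with respect to a measure on $\Lambda$ will mean the integral over $p^{-1}(Y)$.

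The first assertion below is a familiar device, going back to \cite{AMS,Be}.

\begin{lemma}\label{product}
There are a finite set $\Gamma_0\subset\Gamma$ and a constant $C$ with the following property. For all $\gamma,\eta\in\Gamma$, some element $\gamma*\eta\in\gamma\Gamma_0\eta$ satisfies
$$\|\kappa(\gamma*\eta)-\kappa(\gamma)-\kappa(\eta)\|\leq C,\qquad|\gamma*\eta|\geq|\gamma|+|\eta|-C.$$
Moreover, $\sup_n\Sigma_n(Q)<\infty$.
\end{lemma}

\begin{proof}
By Zariski density and compactness, there are $\Gamma_0$ and $c>0$ such that every $(x,y)\in F\times F$ has $\min_\beta\Phi_\beta(\delta x,y)\geq c$ for some $\delta\in\Gamma_0$. Apply this to $(\eta^+,\gamma^-)$. Then $\|\gamma\delta\eta\|\asymp\|\gamma\|\|\eta\|$ in each of our representations, which is the first estimate. If the second failed, then $\gamma^{-1}$ and $\delta\eta$ would converge to the same point of $Z$ along some sequence, forcing $\Phi_\alpha(\delta\eta^+,\gamma^-)\to0$.

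A geodesic from the identity to $\gamma*\eta$ passes uniformly close to $\gamma$. So, for fixed $|\gamma|$ and $|\eta|$, the map $(\gamma,\eta)\mapsto\gamma*\eta$ has bounded multiplicity. As $\Sigma_{n+1}\lesssim\Sigma_n$, there are $n_0$ and $C'$ such that $b_n(s)=\Sigma_{n+n_0}(s)/C'$ is supermultiplicative in $n$ for all $s\in[Q,Q+1]$. If $b_n(Q)>1$ for some $n\geq1$, then $b_n(s)>1$ for some $s>Q$, and so $h_\alpha(\rho)>Q$.
\end{proof}

We now use Patterson's construction. For the general theory of conformal measures on $F$, see Quint \cite{Qu} and Kim--Zimmer \cite{KZ}.

\begin{lemma}\label{measure}
There is a probability measure $\mu$ with support $\Lambda$ such that $\mu(\gamma B)=\int_B|\gamma'|^Qd\mu$ for all $\gamma\in\Gamma$ and Borel sets $B$. The measure $\nu=p_*\mu$ is doubling, and $\nu(tS_\gamma)\asymp e^{-Q\alpha(\gamma)}$ for each $t\geq1$.
\end{lemma}

\begin{proof}
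Choose a finite set $\Lambda_0\subset\Lambda$ and $c>0$ such that every $y\in F$ has $\min_\beta\Phi_\beta(x,y)\geq2c$ for some $x\in\Lambda_0$. Let $\theta_x(\gamma)=\max\{\Phi_\alpha(x,\gamma^-)-c,0\}$ and
$$\mu_n=\sum_{x\in\Lambda_0}\sum_{|\gamma|\leq n}\theta_x(\gamma)|\gamma'(x)|^Q\delta_{\gamma x}.$$
By \eqref{deriv}, the mass of $\mu_n$ is comparable to $\sum_{j\leq n}\Sigma_j(Q)$, which tends to infinity by \eqref{diverge}. Fix $\eta\in\Gamma$. Then $\theta_x(\eta\gamma)-\theta_x(\gamma)\to0$ as $|\gamma|\to\infty$, and $|\gamma'(x)|\lesssim e^{-\alpha(\gamma)}$ whenever either term is non-zero. As $\Sigma_n(Q)$ is bounded, the total variation of $\eta_*(|\eta'|^Q\mu_n)-\mu_n$ is $o(\mu_n(\Lambda))$. Any weak limit $\mu$ of $\mu_n/\mu_n(\Lambda)$ therefore transforms as claimed. It has full support by minimality.

By Lemma \ref{thick} and compactness, for each $c>0$ we have
\begin{equation}\label{spread}
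\inf_{z\in Z,\ y\in F}\int_{B(z,c)}\Phi^*(x,y)^Qd\mu(x)>0.
\end{equation}
The estimate for $\nu(tS_\gamma)$ follows from this, (S2), \eqref{deriv}, and \eqref{compact}. It implies that $\nu$ is doubling.
\end{proof}

The transformation rule says that the $Q$-energy is $\Gamma$-invariant:
\begin{equation}\label{invariant}
\int_{\gamma Y}|Df|^Qd\mu=\int_Y|D(f\circ\gamma)|^Qd\mu.
\end{equation}

\begin{lemma}\label{recur}
For each $\eta\in\Gamma$, $\nu$-almost every point lies in $S_{\gamma*\eta}$ for infinitely many $\gamma$. In particular, almost every point lies in the cells $S_{\gamma_n}$ of some regular sequence $\gamma_n$.
\end{lemma}

\begin{proof}
We have $S_{\gamma*\eta}\subset tS_\gamma$ with $t$ independent of $\gamma$ and $\eta$. For fixed $\eta$, these two balls have comparable measure. So the complement of $\bigcup_{|\gamma|\geq n}S_{\gamma*\eta}$ has no density points, and is null. For the last statement, let $\eta$ run through the powers of a loxodromic element.
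\end{proof}

\section{Harmonic functions on limit sets}\label{harmsec}

A \emph{test function} on an open set $V\subset Z$ is a function $f\in C^\infty(F_\alpha)$ with $\xi^{-1}(\supp f)\subset V$. A function $\varphi$ that is smooth near $\xi(V)$ is \emph{harmonic on $V$} if
$$\int|D\varphi|^{Q-2}\langle D\varphi,Df\rangle\,d\mu=0$$
for all such $f$. Our goal in this section is the following.

\begin{theorem}\label{harmonic}
If $g\oo\in\Lambda$ and $v\in\g_{-\alpha}$, then $\pi_v\circ g^{-1}$ is harmonic on $Z\setminus\{p(g\oo)\}$.
\end{theorem}

We first compare the energy with the sums in Proposition \ref{modulus}.

\begin{lemma}\label{poincare}
There is a constant $C$ such that, for all $f\in C^\infty(F_\alpha)$,
$$\limsup_{n\to\infty}\sum_{|\gamma|=n}(\osc_{S_\gamma}f\circ\xi)^Q\leq C\int|Df|^Qd\mu.$$
\end{lemma}

\begin{proof}
Let $\ell\neq0$ be a linear function on $\uu_\alpha\simeq\cC$. Its pullback to $N^-$ is annihilated by the left-invariant fields in $\g_{-\beta}$, for all simple $\beta\neq\alpha$. Together with $\g_{-\alpha}$, these generate the Lie algebra of $N^-$, so $D\ell$ is not identically zero. By Lemma \ref{thick}, no translate of $D\ell$ vanishes on a non-empty open subset of $\Lambda$. Write $\gamma=kal$. By (S2), \eqref{compact}, and compactness of $K$ and of the unit sphere of linear functions, we obtain
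$$\|\ell\|^Q\lesssim\int_{\gamma^{-1}S_\gamma}|D(\ell\circ l)|^Qd\mu,$$
uniformly in $\ell$ and in large $|\gamma|$.

By Taylor's theorem, $f\circ ka$ differs from an affine function by $O_f(e^{-2\alpha(\gamma)})$ in $C^1$ on compact subsets of $\cC$. Using \eqref{invariant}, we deduce that
$$(\osc_{S_\gamma}f\circ\xi)^Q\lesssim\int_{S_\gamma}|Df|^Qd\mu+O_f(e^{-2Q\alpha(\gamma)}).$$
Now sum over $|\gamma|=n$, using (S1) and the fact that $\Sigma_n(2Q)\to0$.
\end{proof}

The forms $Df$, with $f$ admissible, make up an affine subspace of $L^Q(\mu;E^*)$. Let $\Theta$ be the element of least norm in its closure. Proposition \ref{modulus} and Lemma \ref{poincare} show that $\Theta\neq0$. Its Euler--Lagrange equation is
\begin{equation}\label{EL}
\int|\Theta|^{Q-2}\langle\Theta,Df\rangle\,d\mu=\|\Theta\|_Q^Q>0\qquad\text{for all admissible }f.
\end{equation}
Hence the integral vanishes for test functions on $Z\setminus(Z_0\cup Z_1)$. Also, $\Theta$ is not almost everywhere zero over this set, because some admissible function is locally constant near $\xi(Z_0\cup Z_1)$.

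\begin{proof}[\textbf{Proof of Theorem \ref{harmonic}}]
Choose admissible $f_j$ with $Df_j\to\Theta$. Let $\vartheta$ and $\vartheta_j$ be the densities of $p_*(|\Theta|^Q\mu)$ and $p_*(|\Theta-Df_j|^Q\mu)$ with respect to $\nu$. After passing to a subsequence, $\vartheta_j\to0$ almost everywhere. By Lemma \ref{recur}, we can find a common Lebesgue point $z\notin Z_0\cup Z_1$ of these densities such that $\vartheta(z)>0$, $\vartheta_j(z)\to0$, and $z\in S_{\gamma_n}$ for a regular sequence $\gamma_n=k_na_nl_n$. We may assume that $k_n\to k$, $l_n\to l$, and $\gamma_n^{-1}\to\omega$. Then $l^{-1}\oo\in\Lambda$ and $p(l^{-1}\oo)=\omega$.

By regularity, $e^{\alpha(\gamma_n)}\Ad(a_n)$ converges on $\uu_\alpha$ to the projection onto $\g_{-\alpha}$. So, for each $j$, there is $v_j\in\g_{-\alpha}$ with
$$e^{\alpha(\gamma_n)}D(f_j\circ\gamma_n)\to D(\pi_{v_j}\circ l)$$
uniformly over compact sets $Y\subset Z\setminus\{\omega\}$. Put $\Theta_n=e^{\alpha(\gamma_n)}\gamma_n^*\Theta$. By (S3) and Lemma \ref{measure},
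$$\limsup_{n\to\infty}\int_Y|\Theta_n-D(\pi_{v_j}\circ l)|^Qd\mu\leq C_Y\vartheta_j(z).$$
It follows that $v_j$ converges to some $v$, and that $\Theta_n\to D(\pi_v\circ l)$ in $L^Q$ over each $Y$. For large $n$, the sets $\gamma_n^{-1}S_{\gamma_n}$ lie in a single such $Y$, and the integral of $|\Theta_n|^Q$ over them is $\gtrsim\vartheta(z)$. Thus $v\neq0$. If $f$ is a test function on $Z\setminus\{\omega\}$, then $f\circ\gamma_n^{-1}$ is eventually a test function on $Z\setminus(Z_0\cup Z_1)$, so $\int|\Theta_n|^{Q-2}\langle\Theta_n,Df\rangle\,d\mu=0$. In the limit, $\pi_v\circ l$ is harmonic on $Z\setminus\{\omega\}$.

For this $v$, consider the set of those $g$ with $g\oo\in\Lambda$ that satisfy the conclusion of the theorem. It is non-empty and closed, and it is invariant under $\Gamma$ on the left and $AN^-$ on the right. Its image in the compact space $G/AN^-$ therefore contains a $\Gamma$-minimal set, which projects onto $\Lambda$. By a theorem of Guivarc'h and Raugi \cite{GR} (see also \cite[Section 5]{Da}), the minimal sets of a Zariski dense subgroup in $G/AN^-$ are invariant under right multiplication by $M^\circ$. Hence, whenever $g\oo\in\Lambda$, the function $\pi_{v'}\circ g^{-1}$ is harmonic for all $v'$ in some non-zero $M^\circ$-orbit. If $m_\alpha\geq2$, then $M^\circ$ is transitive on the spheres in $\g_{-\alpha}$ \cite{Ko}. As scalar multiples of harmonic functions are harmonic, the theorem follows for every value of $m_\alpha$.
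\end{proof}

The minimizer also restricts the root $\alpha$.

\begin{prop}\label{selfopp}
We have $\iota\alpha=\alpha$.
\end{prop}

\begin{proof}
Suppose not. Since $h_{\iota\alpha}(\rho)=h_\alpha(\rho)$, Lemma \ref{measure} gives a measure $\nu'$ on $Z$ with $\nu'(tS_\gamma)\asymp e^{-Q\iota\alpha(\gamma)}$. For $z\in S_{\gamma*\eta}$, the ratios $\nu'/\nu$ of the balls about $z$ at the scales of $S_\gamma$ and $S_{\gamma*\eta}$ differ by a factor $\asymp e^{Q(\alpha(\eta)-\iota\alpha(\eta))}$. This factor is unbounded in $\eta$, by Benoist's theorem. By Lemma \ref{recur}, the ratios can have a finite positive limit only on a $\nu$-null set. Hence $\nu'\perp\nu$.

For $|\gamma|=n$ large, choose smooth $\psi_\gamma\colon F_\alpha\to[0,1]$, equal to $1$ on $\xi(S_\gamma)$, with $\xi^{-1}(\supp\psi_\gamma)\subset2S_\gamma$. By (S2), we can take the functions $\psi_\gamma\circ\gamma$ from a fixed finite list, so that $\|D\psi_\gamma\|_Q\lesssim1$ by \eqref{invariant}. Let $u\in C^\infty(F_{\iota\alpha})$ equal $0$ near $\xi^*(Z_0)$ and $1$ near $\xi^*(Z_1)$. For large $n$, there is an admissible function given near $\xi(Z)$ by
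$$f_n=\sum_{|\gamma|=n}u(\xi^*(z_\gamma))\psi_\gamma\Big/\sum_{|\gamma|=n}\psi_\gamma.$$
By (S1) and \eqref{diam}, applied to $\xi^*$, we have $\int_{S_\gamma}|Df_n|^Qd\mu\lesssim\nu'(S_\gamma)$. With $\sigma=p_*(|\Theta|^Q\mu)$, equation \eqref{EL} gives
$$\|\Theta\|_Q^Q\lesssim\sum_{|\gamma|=n}\sigma(S_\gamma)^{1-1/Q}\,\nu'(S_\gamma)^{1/Q}.$$
As $\sigma\perp\nu'$, for any $\delta>0$ there are disjoint compact sets that carry all but $\delta$ of the mass of $\sigma$ and of $\nu'$, respectively. For large $n$, each cell misses one of them. H\"older's inequality then bounds the sum by $C(\delta^{1-1/Q}+\delta^{1/Q})$. Since $Q>1$, this is a contradiction for small $\delta$.
\end{proof}

\section{Fibers of limit sets in the full flag manifold}\label{fibersec}

The map $p\colon\Lambda\to Z$ need not be injective, and Dey, Douba, and Tsouvalas \cite{DDT} have shown that it need not be a fibration. Nevertheless, it has the following structure. The proof does not use the assumption on $h_\alpha(\rho)$.

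\begin{theorem}\label{fibers}
Suppose that $\iota$ is trivial. Then there is $I\subset\Delta\setminus\{\alpha\}$ such that $\Lambda$ is a union of fibers of $F\to G/P_I$, and $p^{-1}(z)$ is a single such fiber for a dense set of $z\in Z$.
\end{theorem}

We take $I$ to be the set of $\beta\in\Delta$ such that, for all $z\in Z$ and $y\in\Lambda$, the function $\Phi_\beta(\cdot,y)$ has a zero on $p^{-1}(z)$. Note that $\alpha\notin I$. Write $L$, $U$, $U^-$ for $L_I$, $U_I$, $U_I^-$, and let $R=Lo$. The fibers of $F\to G/P_I$ are the sets $gR$. Put
$$\Omega=\{g\in G:go\in\Lambda\text{ and }g\oo\in\Lambda\}.$$
Call $g\in\Omega$ \emph{periodic} if $go$ and $g\oo$ are the attracting and repelling flags of a loxodromic element of $\Gamma$. Such $g$ are dense in $\Omega$.

\begin{lemma}\label{reflect}
For all $g\in\Omega$, we have $gw_Io\in\Lambda$. For a dense set of $g\in\Omega$, the fiber of $p$ through $go$ lies in $gR$.
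\end{lemma}

\begin{proof}
For $w\in W$, let $\Omega_w$ be the set of $g\in\Omega$ such that $gwo$ belongs to the fiber of $p$ through $go$. It is closed, and it is invariant under $\Gamma$ on the left and $MA$ on the right.

Let $\beta\in I$, and let $g$ be periodic, with loxodromic element $\gamma$. The fiber through $go$ is compact and $\gamma$-invariant. By \eqref{bruhat}, it contains a point $x\in gN^-wo$ with $w\notin W_{\Delta\setminus\{\beta\}}$, and so it contains $\lim\gamma^nx=gwo$. Thus the finitely many closed sets $\Omega_w$ with $w\notin W_{\Delta\setminus\{\beta\}}$ cover $\Omega$. One of them, say $\Omega_{w_\beta}$, has non-empty interior. By topological transitivity, $\Omega_{w_\beta}=\Omega$.

Now let $T$ be any fiber of $p$, and let $\widehat T\subset G$ be the Zariski closure of $\{g:go\in T\}$. If $go\in T$, then $gn\in\Omega$ for a Zariski dense set of $n\in N$, and for these we have $gnw_\beta o\in T$. Hence $gw_\beta\in\widehat T$. The elements $h$ with $\widehat Th\subset\widehat T$ form a group, by the descending chain condition. It contains $P$ and all the $w_\beta$, so it is a parabolic subgroup containing $P_I$. Therefore
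\begin{equation}\label{zar}
\widehat TP_I=\widehat T.
\end{equation}

For $\beta\notin I$, consider the pairs $(x,y)\in\Lambda\times\Lambda$ such that $\Phi_\beta(\cdot,y)$ has no zero on the fiber through $x$. They form a non-empty invariant open set, which is therefore dense. Let $g$ be periodic, with loxodromic element $\gamma$, and suppose that $(go,g\oo)$ lies in all these sets. Such $g$ are dense in $\Omega$. By \eqref{bruhat}, the fiber $T$ through $go$ lies in $gN^-W_Io=gU^-R$. As $T$ is compact and $\gamma^{-1}$ expands the $U^-$-coordinate, we get $T\subset gR$. By \eqref{zar}, $T$ is Zariski dense in $gR$, so it contains a point $x$ of the open Bruhat cell $gNw_Io$ of $gR$. Then $gw_Io=\lim\gamma^{-n}x\in T$. Since $\Omega_{w_I}$ is closed, it equals $\Omega$.
\end{proof}

We now apply the closed subgroup theorem to a group of holonomies, an idea familiar from Brin's work on frame flows \cite{Br}.

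\begin{proof}[\textbf{Proof of Theorem \ref{fibers}}]
As $w_0$ is central in $W$, it normalizes $L$, and $\check R=L\oo$ is equal to $w_0R$. The group $U$ fixes $R$ pointwise, and $U^-$ fixes $\check R$ pointwise. There is a continuous $P_I$-equivariant map $j$ from the open set $P_I\oo$ to $R$ with $j(\oo)=w_Io$. It restricts to an $L$-equivariant bijection $\check R\to R$, whose inverse is $w_0jw_0^{-1}$.

Put $T(g)=R\cap g^{-1}\Lambda$, and call $g$ \emph{good} if both $gR$ and $g\check R$ meet $\Lambda$. We claim that
\begin{equation}\label{persp}
T(g)=j(\check R\cap g^{-1}\Lambda)\qquad\text{for good }g.
\end{equation}
To prove the inclusion $\supset$, we may multiply $g$ on the right by an element of $L$ and assume that $go\in\Lambda$. Each point of $\check R\cap g^{-1}\Lambda$ is a limit of points $n\oo\in g^{-1}\Lambda$ with $n\in N$. Since $gn\in\Omega$, Lemma \ref{reflect} gives $j(n\oo)=nw_Io\in g^{-1}\Lambda$, and the inclusion follows by continuity. Applying it to the good element $gw_0$ gives the reverse inclusion.

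We have $T(gu)=T(g)$ for $u\in U$, and $T(gh^{-1})=hT(g)$ for $h\in L$. By \eqref{persp}, we also have $T(gu^-)=T(g)$ for $u^-\in U^-$, provided that $g$ and $gu^-$ are good.

Fix $g\in\Omega$, and let $H\subset L$ be the stabilizer of $T(g)$, a closed subgroup. Flags $x$ near $go$ and $y$ near $g\oo$ determine $u^-\in U^-$ and $u\in U$ by $x\in gu^-R$ and $y\in gu\check R$. Write
$$u^{-1}u^-=u_1^-hu_1\in U^-LU,$$
so that $h=h(x,y)$ is real-analytic. If $x,y\in\Lambda$, then $gu$, $gu^-$, and $guu_1^-=gu^-u_1^{-1}h^{-1}$ are all good. Hence
$$T(g)=T(gu)=T(guu_1^-)=hT(gu^-)=hT(g).$$
So the map $(x,y)\mapsto h(x,y)H\in L/H$ is constant on $\Lambda\times\Lambda$ near $(go,g\oo)$. By Lemma \ref{thick}, applied in each variable, it is constant near this point in $F\times F$. That is, $h\in H$ for all $u$ and $u^-$ near the identity.

Let $\mathfrak l$, $\uu$, $\uu^-$ be the Lie algebras of $L$, $U$, $U^-$. Taking the mixed derivative of $h$ in $u$ and $u^-$, we find that the Lie algebra of $H$ contains the projection $\mathfrak l_0$ of $[\uu,\uu^-]$ to $\mathfrak l$. The space $\uu^-\oplus\mathfrak l_0\oplus\uu$ is a non-zero ideal of $\g$, so $\mathfrak l_0=\mathfrak l$. Thus $H$ contains $L^\circ$, which is transitive on $R$. We conclude that $gR\subset\Lambda$ for all $g\in\Omega$. Together with Lemma \ref{reflect}, this proves the theorem.
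\end{proof}

\subsection{Analytic continuation}
We can now free the pole in Theorem \ref{harmonic} from the limit set.

\begin{prop}\label{continue}
Suppose that $\iota$ is trivial, or that \textup{(b)} holds, or that $Q$ is an even integer. Then there are $g_0\in K$ with $g_0\oo\in\Lambda$, and a non-empty open set $V_0\subset Z$ whose closure omits $p(g_0\oo)$, such that $\pi_v\circ g^{-1}$ is harmonic on $V_0$ for all $v$ and all $g$ in a neighborhood of $g_0$ in $G$.
\end{prop}

\begin{proof}
Let $G$ act linearly on sections $J$ of $E^*$ by
$$g\star J=|(g^{-1})'|^{Q-2}(g^{-1})^*J.$$
Take $J=|D\pi_v|^{Q-2}D\pi_v$, which is continuous over $\cC$ and $N^-$-invariant. For each test function $f$ on $V_0$, we must show that
$$\Psi(g)=\int\langle g\star J,Df\rangle\,d\mu$$
vanishes near $g_0$. By Theorem \ref{harmonic}, it vanishes when $g\oo\in\Lambda$. We work in a small connected neighborhood of $g_0$ that is a product for the submersion $g\mapsto g\oo$. By Lemma \ref{thick}, a real-analytic function on this neighborhood that vanishes when $g\oo\in\Lambda$ is zero.

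In the last two cases, take any $g_0$ and $V_0$ as in the statement. If $Q$ is even, then $J$ is real-analytic. If (b) holds, then transversality for the neighbors of $\alpha$ and \eqref{tau} show that $\tau>0$ on $g_0^{-1}p^{-1}(\overline{V_0})$, so $J$ is real-analytic near this compact set. Either way $\Psi$ is real-analytic, and we are done.

Suppose that $\iota$ is trivial. Choose $g_1\in\Omega$ for which $g_1R$ is a fiber $p^{-1}(z)$, and choose $g_0\in K$ with $g_0\oo=g_1\oo$. The open set $O=U^-R$ lies over $\cC$ and is invariant under $LU^-$, so $g_1R\subset g_1O=g_0O$. If $V_0$ is a small neighborhood of $z$, then $p^{-1}(\overline{V_0})\subset gO$ for all $g$ near $g_0$.

Let $\psi$ be a real-analytic function on the compact group $K\cap L$, and define a section over $O$ by
$$J_\psi=\int_{K\cap L}\psi(k)\,k\star J\,dk.$$
It is $U^-$-invariant, because $L$ normalizes $U^-$. For $u\in U^-$ and $k_1\in K\cap L$, we therefore have
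$$\big((uk_1)^{-1}\star J_\psi\big)(o)=\int_{K\cap L}\psi(k_1k)\,(k\star J)(o)\,dk,$$
which is real-analytic in $(u,k_1)$. As $(u,k_1)\mapsto uk_1o$ is a submersion onto $O$, the section $J_\psi$ is real-analytic. Hence so is the function
$$g\mapsto\int\langle g\star J_\psi,Df\rangle\,d\mu=\int_{K\cap L}\psi(k)\Psi(gk)\,dk.$$
If $g\oo\in\Lambda$, then $gk\oo\in gw_0R\subset\Lambda$ for all $k\in K\cap L$, by Theorem \ref{fibers}, so this function vanishes at $g$. It is thus zero on our neighborhood of $g_0$. As real-analytic functions $\psi$ are dense among continuous ones, $\Psi$ vanishes there too.
\end{proof}

\section{Rigidity in the case of equality}\label{mainproof}

After conjugating $\rho$ by an element of $K$, we may take $\oo$ to be any prescribed point of $\Lambda$. Let $V_0\subset Z$ be a non-empty open set whose closure omits $p(\oo)$. We study the map
$$\bar q=q\circ\xi\colon V_0\to\G.$$
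Let $\bar\mu=\tau^Q\mu$ on $p^{-1}(V_0)$, and let $\bar\nu=p_*\bar\mu$. Both measures have full support, by Lemma \ref{thick}.

An orthonormal basis of $\g_{-\alpha}$ determines functions $\pi_i$ on $\cC$ and left-invariant fields $X_i$ on $\G$. We write $\nabla$ for the horizontal gradient and $\vol$ for Haar measure on $\G$. For $f$ smooth near $\xi(V_0)$, define
$$X_if=\tau^{-2}\langle Df,D\pi_i\rangle$$
where $\tau>0$. This is a derivation, and $X_i(\varphi\circ q)=(X_i\varphi)\circ q$. If $f$ is a test function on $V_0$, then $|X_if|\lesssim\tau^{-1}$ is $\bar\mu$-integrable, and the harmonicity of $\pi_i$ reads
\begin{equation}\label{parts}
\int X_if\,d\bar\mu=0.
\end{equation}

\begin{lemma}\label{dimension}
The set $\bar q(V_0)$ has positive Haar measure. If $Q$ is the topological dimension of $Z$, then $Q=m_\alpha$.
\end{lemma}

\begin{proof}
Let $f\geq0$ be a test function that is not zero on $\xi(V_0)$. By \eqref{parts}, the horizontal derivatives of the measure $q_*(f\bar\mu)$ are the finite measures $q_*((X_if)\bar\mu)$. The $L^1$ Sobolev inequality on $\G$ \cite{VSC}, applied to mollifications, shows that $q_*(f\bar\mu)$ is absolutely continuous. This gives the first claim.

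By \eqref{diam}, (S1), and Lemma \ref{measure}, we have $\mathcal H^Q(\xi(Y))\lesssim\nu(Y)$ for all open, and hence all Borel, sets $Y\subset Z$. A Lipschitz image of $\xi(V_0)$ has positive measure in $\g_{-\alpha}$ by the first claim, so $Q\geq m_\alpha$.

Suppose that $Q>m_\alpha$. If $\beta(\gamma)\geq b$ for all $\beta\in\Delta$, then by \eqref{compact} the set $\xi(S_\gamma)$ lies in a box with $m_\alpha$ sides of length $\lesssim e^{-\alpha(\gamma)}$ and all others of length $\lesssim e^{-\alpha(\gamma)-b}$. Its Hausdorff $Q$-content is therefore $\lesssim e^{-b(Q-m_\alpha)}\nu(S_\gamma)$. By Lemma \ref{recur} and Vitali's covering theorem, disjoint cells of this kind cover $\nu$-almost all of $Z$. Letting $b\to\infty$ gives $\mathcal H^Q(\xi(Z))=0$. By Szpilrajn's theorem, $Z$ cannot then have topological dimension $Q$.
\end{proof}

In the next two lemmas, \emph{we assume that the conclusion of Proposition \ref{continue} holds with $g_0=1$.}

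\begin{lemma}\label{QQ}
We have $Q=Q_0$.
\end{lemma}

\begin{proof}
Let $G_\alpha$ be the connected rank-one subgroup whose Lie algebra is generated by $\g_{\pm\alpha}$. It acts conformally on the sphere $G_\alpha o=\G\cup\{\infty\}$. Since it normalizes the kernel of $q\colon N^-\to\G$, we have $q\circ g=g\circ q$ for $g\in G_\alpha$, wherever both sides are defined. Fix such a $g$ that is close to the identity and moves $\infty$. Its conformal factor $r_g$ on $\G\setminus\{g^{-1}\infty\}$ is positive and real-analytic, and it tends to $0$ at infinity. So $r_g$ is not constant on any open set.

For a unit vector $v$, write $\pi_v\circ g=\varphi_v\circ q$. Then $|\nabla\varphi_v|=r_g$. Let $\Delta_s\varphi=\sum X_i(|\nabla\varphi|^{s-2}X_i\varphi)$. As $\varphi_v$ is a horizontal linear function composed with $g$, the conformal invariance of the $Q_0$-energy gives $\Delta_{Q_0}\varphi_v=0$. Hence
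$$\Delta_Q\varphi_v=(Q-Q_0)\,r_g^{Q-3}\langle\nabla r_g,\nabla\varphi_v\rangle.$$
On the other hand, $\varphi_v\circ q$ is harmonic on $V_0$. By \eqref{parts}, every test function $f$ satisfies
$$0=\sum_i\int\big((|\nabla\varphi_v|^{Q-2}X_i\varphi_v)\circ q\big)X_if\,d\bar\mu=-\int f\cdot(\Delta_Q\varphi_v)\circ q\,d\bar\mu.$$
So $\Delta_Q\varphi_v=0$ on $\bar q(V_0)$. The vectors $\nabla\varphi_v$ span the horizontal space, so if $Q\neq Q_0$, then $\nabla r_g=0$ on $\bar q(V_0)$. By Lemma \ref{thick}, applied to $(\nabla r_g)\circ q$, the gradient $\nabla r_g$ would then vanish on an open subset of $\G$, which is impossible.
\end{proof}

Call a non-empty open set $V\subset V_0$ a \emph{sheet} over an open ball $B\subset\G$ if $\bar q$ maps $V$ properly to $B$. In this situation, each $\varphi\in C_c^\infty(B)$ yields a test function on $V$ that agrees with $\varphi\circ q$ near $\xi(V)$. To obtain it, multiply $\varphi\circ q$ by a cutoff that equals $1$ near the compact set $\xi(V\cap\bar q^{-1}(\supp\varphi))$. By \eqref{parts}, the measure $\bar q_*(\bar\nu|_V)$ has vanishing horizontal derivatives on $B$. Hence
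\begin{equation}\label{degree}
\bar q_*(\bar\nu|_V)=\deg(V)\vol|_B
\end{equation}
for some real number $\deg(V)>0$. By properness, $\bar q(V)=B$.

\begin{lemma}\label{sheet}
There is a sheet $V$ over a ball $B$ such that almost every point of $B$ has exactly one preimage in $V$.
\end{lemma}

\begin{proof}
Let $S_\gamma\subset V_0$ be a cell of large level, and write $\gamma=nak\in N^-AK$. Then $q\circ\gamma$ is obtained from $q\circ k$ by a dilation, of ratio $t$ say, followed by a translation. The flag $k^{-1}\oo=\gamma^{-1}\oo$ lies over $\gamma^{-1}p(\oo)$, which by (S2) is at a definite distance from $\gamma^{-1}S_\gamma$. So $k\xi(\gamma^{-1}S_\gamma)$ lies in a fixed compact subset of $\cC$, and $\vol(\bar q(S_\gamma))\lesssim t^{Q_0}$. By \eqref{invariant}, \eqref{tau}, and \eqref{spread},
$$\bar\nu(S_\gamma)=t^Q\int_{\gamma^{-1}S_\gamma}\tau(kx)^Qd\mu(x)\gtrsim t^Q.$$
Lemma \ref{QQ} now gives $\vol(\bar q(S_\gamma))\lesssim\bar\nu(S_\gamma)$.

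For $V\subset V_0$ open and $b\in\G$, we have
$$\#(V\cap\bar q^{-1}(b))\leq\liminf_{n\to\infty}\sum_{|\gamma|=n,\ S_\gamma\subset V}\mathbf 1_{\bar q(S_\gamma)}(b).$$
By Fatou's lemma, the integral of the right side is $\lesssim\bar\nu(V)$. So almost every fiber of $\bar q$ is finite, and $\vol(\bar q(V))\lesssim\bar\nu(V)$. In particular, the degrees of all sheets have a positive lower bound.

A point $z$ in a finite fiber has arbitrarily small neighborhoods that are sheets. Indeed, take a small neighborhood $V'$ whose boundary misses the fiber, take a ball $B$ about $\bar q(z)$ that misses $\bar q(\partial V')$, and use $V'\cap\bar q^{-1}(B)$. Such points $z$ exist by Lemma \ref{dimension}.

Choose a sheet $V$ whose degree is less than twice the infimum of all degrees. If a finite fiber had two points in $V$, they would lie in disjoint sheets $V_1,V_2\subset V$. Then \eqref{degree} would give $\deg(V)\geq\deg(V_1)+\deg(V_2)$, contrary to the choice of $V$.
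\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{mainthm}}]
We proved the inequality in Section \ref{anosov}. A uniform lattice in a group of rank one has $h_\alpha=Q_0$, and $Q_0=Q$ by a theorem of Pansu \cite{Pa}.

Conversely, suppose that equality holds. We check that Proposition \ref{continue} applies. If $(G,\alpha)$ is not exceptional, then $\iota$ is trivial by Proposition \ref{selfopp}. If it is exceptional, then $\g$ is split, complex, or a special linear algebra over the quaternions, so $m_\alpha\in\{1,2,4\}$. In this case (c) implies that $Q$ is even, by Lemma \ref{dimension} and the assumption $Q>1$. Thus Proposition \ref{continue} applies under each of (a), (b), (c). Conjugate $\rho$ so that $g_0=1$, and let $V$ and $B$ be as in Lemma \ref{sheet}. Note that $Q=Q_0\geq2$.

If $G$ has rank one, then $F=F_\alpha$ and $q$ identifies $\cC$ with $\G$. So $\Lambda$ contains the open set $B$. By minimality, $\Lambda$ is open, and hence $\Lambda=F$. Anosov subgroups in rank one are convex-cocompact \cite{GW}, so $\rho(\Gamma)$ is a uniform lattice.

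Suppose that $G$ has higher rank. Then $\alpha$ has a neighbor $\beta$. Fix a non-zero $\zeta\in\g_\beta$. Then $\exp(t\zeta)$ acts linearly on $\uu_\alpha\simeq\cC$, and
$$\pi_1\circ\exp(t\zeta)=\pi_1+t\ell+O(t^2),\qquad\ell(X)=\langle v_1,[\zeta,X_{-\alpha-\beta}]\rangle,$$
where $v_1$ is the first basis vector of $\g_{-\alpha}$. Since $\langle-\alpha,\beta\rangle>0$, the representation theory of $\mathfrak{sl}_2$ gives $[\zeta,\g_{-\alpha-\beta}]=\g_{-\alpha}$. Thus $\ell\neq0$.

The functions $\pi_1\circ\exp(t\zeta)$ are harmonic on $V_0$ for small $t$. Test this against $\varphi\circ q$ on $V$, where $\varphi\in C_c^\infty(B)$, and differentiate at $t=0$. This is allowed because $Q\geq2$. The set where $\tau=0$ contributes nothing, as $D(\varphi\circ q)$ vanishes there. We obtain
$$\sum_ia_i\int_V(X_i\ell)\cdot(X_i\varphi)\circ q\,d\bar\mu=0,$$
where $a_1=Q-1$ and $a_i=1$ for $i>1$. With $\mathcal L=\sum a_iX_i^2$, equation \eqref{parts} turns this into
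$$\int_V\ell\cdot(\mathcal L\varphi)\circ q\,d\bar\mu=0.$$

By Lemma \ref{sheet} and \eqref{degree}, there is a bounded measurable function $u$ on $B$ with $\ell\circ\xi=u\circ\bar q$ at $\bar\nu$-almost every point of $V$. The last display says that $\mathcal Lu=0$ in the sense of distributions. By H\"ormander's theorem \cite{Ho}, we may take $u$ to be smooth. As $\bar\nu$ has full support, the smooth function $\ell-u\circ q$ vanishes on the open subset $p^{-1}(V)$ of $\Lambda$. Its differential is nowhere zero, because $\ell$ is a non-zero linear function of $X_{-\alpha-\beta}$ and $q$ does not depend on this coordinate. This contradicts Lemma \ref{thick}.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{maincor}}]
Passing to a subgroup of finite index changes neither $Q$ nor the critical exponent, so we may assume that $\rho(\Gamma)\subset H^\circ$. The group $H^\circ$ is semisimple without compact factors, and it acts irreducibly and proximally (see \cite[Section 2]{BCLS}). Let $\chi$ be its highest restricted weight. Then
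$$\log\frac{s_1}{s_2}(\gamma)=\min\{\alpha(\gamma):\langle\chi,\alpha\rangle>0\}+O(1),$$
where $\alpha$ runs over the simple roots of $H^\circ$. If $\rho(\Gamma)$ is a uniform lattice in rank one, this gives $h_{\alpha_1}(\rho)=Q$.

Conversely, suppose that $h_{\alpha_1}(\rho)=Q$. Each simple factor of $H^\circ$ has a simple root $\alpha$ with $\langle\chi,\alpha\rangle>0$. The projection of $\rho$ to the adjoint group of this factor is Zariski dense and $\alpha$-Anosov, with $h_\alpha\leq Q$. By Theorem \ref{mainthm}, the factor has rank one and the image is a uniform lattice. Each of these lattices is the quotient of $\Gamma$ by its maximal finite normal subgroup, and none is Fuchsian, since $Q>1$. If there were two factors, Mostow rigidity would place the image of $\Gamma$ in their product inside the graph of an isomorphism. This contradicts Zariski density, so $H^\circ$ is simple.
\end{proof}

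\end{document}
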